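\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bw}{\mathbf w}
\newcommand{\bt}{\mathbf t}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\Leb}{\mathcal L}
\newcommand{\IFS}{\mathscr I}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Jac}{Jac}

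\begin{document}

\title[Dimension formulas for typical IFSs and repellers]{Dimension formulas for typical non-conformal iterated function systems and repellers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all $d\geq 1$ and $1\leq r\leq\infty$, the attractor of a generic $C^r$ iterated function system (IFS) on $\R^d$ has Hausdorff and box-counting dimensions equal to the minimum of $d$ and its singularity dimension. The same holds for generic $C^r$ repellers in every dimension. No separation, domination or bound on the contraction ratios is assumed. For $r>1$ we obtain the formula, and its analogue for each ergodic measure, for almost every member of an explicit family of perturbations of an arbitrary IFS. We also show that translations of the maps suffice, under the usual norm condition, when the singularity dimension is at least $d$, and that for $d\geq 2$ they can fail at every smaller positive value. This answers two questions of Feng and Simon.
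\end{abstract}

\maketitle

\section{Introduction}\label{S-1}

The dimension of an invariant set of a smooth contracting or expanding system is expected to be determined, outside exceptional cases, by the differentials of the system. For conformal systems with separation this is the formula of Bowen and Ruelle \cite{Bowen,Ruelle}. For affine iterated function systems (IFSs) whose linear parts have norms less than $1/2$, it holds for almost all translations by the work of Falconer \cite{Falconer88}, Solomyak \cite{Solomyak}, and Jordan, Pollicott and Simon \cite{JPS}. It also holds for individual affine systems under irreducibility and separation assumptions; see \cite{BHR} for the plane and \cite{LPZ} for arbitrary dimension.

For systems which are neither conformal nor affine, the expected value is the singularity dimension introduced in \cite{Falconer94}. Extending \cite{Falconer94,Zhang}, Feng and Simon \cite{FS1} showed that it bounds the upper box-counting dimension of every $C^1$ attractor and repeller. In \cite{FS2} they proved that the bound is attained at almost every parameter of a family satisfying a generalized transversality condition (GTC). They verified this condition, under a norm bound, for the translations of an IFS which is dominated lower triangular, conformal, or a direct product of such systems. They then asked whether these structural assumptions can be dropped (\cite[Question 1]{FS2}), and whether the formula holds for a generic $C^1$ IFS (\cite[Question 2]{FS2}).

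B\'ar\'any and K\"aenm\"aki \cite{BK} subsequently treated further planar systems with triangular differentials. The strongest generic result known to us is due to Li, Pan, Tong and Xu \cite{LPTX}. Using additive combinatorics, they proved the formula for $C^r$-generic repellers on surfaces and for $C^r$-generic planar IFSs with the strong separation condition, where $r>1$. They also gave explicit sufficient conditions for an individual planar system.

In this paper we answer both questions. The second has a positive answer in every dimension and every smoothness class $r\geq1$, with overlaps allowed. The answer to the first is positive when the singularity dimension is at least $d$ and, for $d\geq 2$, negative at every smaller positive value.

We need some notation. Fix $\ell\geq2$, a compact set $Z\subset\R^d$ with non-empty interior, and a closed ball $Q\supset Z$. For $1\leq r\leq\infty$ let $X^r=C^r(Q,\R^d)^\ell$, with the H\"older norm when $r$ is finite and not an integer. Let $\IFS^r$ be the set of $\F=\{f_i\}_{i=1}^\ell\in X^r$ such that $f_i(Z)\subset\inte Z$ and, for some $0<\theta_0\leq\theta<1$,
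\begin{equation}\label{e-lip}
\theta_0|x-y|\leq|f_i(x)-f_i(y)|\leq\theta|x-y|\qquad(x,y\in Z,\ 1\leq i\leq\ell).
\end{equation}
Its elements are the \emph{$C^r$ IFSs on $Z$}. The set $\IFS^r$ is open in $X^r$, so it is a Baire space.

Write $\Sigma=\{1,\ldots,\ell\}^\N$ and let $\sigma$ be the left shift. The coding map of $\F$ is $\Pi\bi=\lim_n f_{i_1}\circ\cdots\circ f_{i_n}(z)$, where $z\in Z$, and the attractor is $K=\Pi(\Sigma)$. The singularity dimension $\dim_S\F$, and the Lyapunov dimension $\dim_{L,\F}\mu$ of an ergodic measure $\mu$ on $\Sigma$, are recalled in Section \ref{S-2}. For a measure $\nu$ on $\R^d$, $\underline{\dim}_H\nu$ denotes the essential infimum of its lower local dimension and $\overline{\dim}_P\nu$ the essential supremum of its upper local dimension. When the two agree, $\nu$ is \emph{exact dimensional} and their value is written $\dim\nu$. Lebesgue measure on $\R^d$ is denoted by $\Leb_d$, and $B(x,\rho)$ is a closed ball.

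Our perturbations translate the maps locally, at all places and scales. Fix a $C^\infty$ function $\psi:\R^d\to[0,1]$ which equals $1$ on $B(0,2)$ and vanishes outside $B(0,3)$. For $q\geq1$ fix a maximal $2^{-q}$-separated set $Y_q\subset Z$, and put $\Gamma=\{(i,q,z):1\leq i\leq\ell,\ q\geq1,\ z\in Y_q\}$.

\begin{de}\label{de-local}
Let $1<r<\infty$ and $0<\kappa\leq1$. Let
$$\Omega=\prod_{(i,q,z)\in\Gamma}B\big(0,\kappa2^{-(r+2)q}\big),$$
and let $\eta$ be the product of the normalized Lebesgue measures on these balls of $\R^d$. The \emph{local translational family} generated by $\F\in X^r$ consists of the tuples $\F^t=\{f^t_i\}_{i=1}^\ell$, $t\in\Omega$, where
\begin{equation}\label{e-family}
f_i^t(x)=f_i(x)+\sum_{q\geq1}\sum_{z\in Y_q}\psi\big(2^q(x-z)\big)\,t_{i,q,z}.
\end{equation}
We set $\Omega^*=\{t\in\Omega:\F^t\in\IFS^r\}$.
\end{de}

For fixed $q$ the supports in \eqref{e-family} have bounded overlap. Hence the series converges in $C^r$, uniformly in $t$, and its norm is $O(\kappa)$. In particular $\Omega^*=\Omega$ if $\F\in\IFS^r$ and $\kappa$ is small. Objects associated with $\F^t$ carry the superscript $t$. Our first result is the following.

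\begin{thm}\label{thm-ae}
Let $1<r<\infty$, and let $(\F^t)$ be the local translational family generated by an arbitrary $\F\in X^r$.
\begin{itemize}
\item[(i)] Let $\mu$ be an ergodic measure on $\Sigma$. For $\eta$-a.e.\ $t\in\Omega^*$ the measure $\Pi^t_*\mu$ is exact dimensional with
$$\dim\Pi^t_*\mu=\min\{d,\dim_{L,\F^t}\mu\},$$
and it is absolutely continuous if $\dim_{L,\F^t}\mu>d$.
\item[(ii)] For $\eta$-a.e.\ $t\in\Omega^*$ we have
$$\dim_HK^t=\dim_BK^t=\min\{d,\dim_S\F^t\},$$
and $\Leb_d(K^t)>0$ if $\dim_S\F^t>d$.
\end{itemize}
\end{thm}

These are the conclusions of \cite[Theorems 1.2 and 1.6]{FS2}, with no transversality hypothesis, no structural assumption on the differentials and no norm bound. In exchange we require H\"older differentials and use more parameters; Theorem \ref{thm-ex} shows that ordinary translations would not be enough. Since $\eta$ does not depend on $\F$, the theorem is a statement of prevalence type \cite{HSY}. It differs from the results on random systems in \cite{LY,JPS}, where new noise is added at each iteration. Here the maps are perturbed only once.

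The next theorem includes the case $r=1$ and answers \cite[Question 2]{FS2}.

\begin{thm}\label{thm-gen}
For every $1\leq r\leq\infty$ there is a residual subset of $\IFS^r$ on which
$$\dim_HK=\dim_BK=\min\{d,\dim_S\F\}.$$
\end{thm}

We turn to repellers. Let $\mathbf M$ be a smooth $d$-dimensional Riemannian manifold without boundary, and give $C^r(\mathbf M,\mathbf M)$ the topology of $C^r$ convergence on compact sets. A non-empty compact set $K=T(K)$ is a \emph{repeller} of a $C^1$ map $T$ if $\|(D_xT)^{-1}\|<1$ on $K$ and $K=\bigcap_{n\geq0}T^{-n}V$ for some open $V\supset K$. Repellers are structurally stable (see \cite[Section 6.1]{PU}). That is, for suitable $V$ there is a $C^1$-open set $\mathscr V\ni T$ such that for $T'\in\mathscr V$ the set $K_{T'}=\bigcap_{n\geq0}T'^{-n}V$ is a repeller of $T'$, conjugate to $K$ by a homeomorphism depending continuously on $T'$. Let $\dim_ST'$ be the zero of the sub-additive pressure of $\{\log\phi^s((D_xT'^n)^{-1})\}_n$ on $K_{T'}$, where $\phi^s$ is the singular value function.

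\begin{thm}\label{thm-rep}
For every $1\leq r\leq\infty$ there is a residual subset of $\mathscr V\cap C^r(\mathbf M,\mathbf M)$ on which
$$\dim_HK_{T'}=\dim_BK_{T'}=\dim_ST'.$$
\end{thm}

For $d=2$ and $r>1$, Theorem \ref{thm-rep} and the strongly separated case of Theorem \ref{thm-gen} were proved in \cite{LPTX}. Our proofs do not use that paper, and they give no criterion for an individual system.

Finally we consider ordinary translations. Given $\F\in\IFS^1$, let $\Delta\subset\R^{\ell d}$ be an open ball about $0$ such that $\F^\bt=\{f_i+\bt_i\}_{i=1}^\ell\in\IFS^1$ for all $\bt=(\bt_1,\ldots,\bt_\ell)\in\Delta$. Question 1 of \cite{FS2} asks whether the condition
\begin{equation}\label{e-norm}
\max_{x\in Z}\|D_xf_i\|+\max_{x\in Z}\|D_xf_j\|<1\qquad(i\neq j)
\end{equation}
implies the dimension formula for almost all small $\bt$.

\begin{thm}\label{thm-tr}
Let $\F\in\IFS^1$ satisfy \eqref{e-norm}, and let $\mu$ be an ergodic measure on $\Sigma$. The following hold for $\Leb_{\ell d}$-a.e.\ $\bt\in\Delta$.
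\begin{itemize}
\item[(i)] If $\dim_{L,\F^\bt}\mu\geq d$, then $\dim\Pi^\bt_*\mu=d$. If $\dim_{L,\F^\bt}\mu>d$, then $\Pi^\bt_*\mu\ll\Leb_d$.
\item[(ii)] If $\dim_S\F^\bt\geq d$, then $\dim_HK^\bt=d$. If $\dim_S\F^\bt>d$, then $\Leb_d(K^\bt)>0$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm-ex}
Let $d\geq2$, $0<s<d$ and $\eps>0$. There is a $C^\infty$ IFS $\F$ on a compact convex set $Z\subset\R^d$, with disjoint images $f_i(Z)$ and lower triangular differentials of norm less than $\eps$, such that for every sufficiently small $\bt$,
$$\dim_S\F^\bt=s\qquad\text{and}\qquad\overline{\dim}_BK^\bt<\max\{0,s-d+1\}+\eps.$$
\end{thm}

Thus the range in Theorem \ref{thm-tr} is optimal for $d\geq2$. The example also shows that the ordering of the diagonal entries cannot be omitted from \cite[Theorem 1.6(i)]{FS2}.

Let us describe the method. A translation moves a pair of points, but it also changes the long composition of maps which is then applied to them, and the two effects may cancel. We use instead a bump at a place which the relevant parts of the two orbits visit only once. It moves one point and leaves the composition unchanged. Typical orbits recur slowly, so the small size of the bump costs only a subexponential factor. Perturbing along weakly recurrent orbits is an idea familiar from the work of Kaloshin and Hunt \cite{KaHu} on periodic points. The passage from a transversality estimate to dimension follows \cite{Falconer88,PS,JPS,FS2}. For the generic results we use dominated subsystems of the kind constructed in \cite{Katok,FSh,CPZ}, and show that a dimension bound for such a subsystem survives $C^1$ perturbations. That step is in the spirit of the semicontinuity theorems in \cite{HS,Feng}.

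Section \ref{S-2} contains preliminaries. Theorem \ref{thm-ae}(i) is proved in Section \ref{S-3}, and Theorems \ref{thm-ae}(ii) and \ref{thm-gen} in Section \ref{S-4}. Sections \ref{S-5}, \ref{S-6} and \ref{S-7} are devoted to Theorems \ref{thm-rep}, \ref{thm-tr} and \ref{thm-ex}, respectively.

\section{Preliminaries}\label{S-2}

\subsection{Singularity dimension and Lyapunov dimension}
Let $\Sigma_n$ be the set of words of length $n$. We write $[u]$ for the cylinder of a word $u$, and $f_u=f_{u_1}\circ\cdots\circ f_{u_n}$. The first $n$ letters of $\bi$ form $\bi|n$, and $\bi\wedge\bj$ is the longest common prefix of $\bi$ and $\bj$.

For an invertible matrix $M$ with singular values $\alpha_1\geq\cdots\geq\alpha_d$, put $\phi^s(M)=\alpha_1\cdots\alpha_k\alpha_{k+1}^{s-k}$ if $k=\lfloor s\rfloor<d$, and $\phi^s(M)=|\det M|^{s/d}$ if $s\geq d$. The function $s\mapsto\log\phi^s(M)$ is concave on $[0,d]$. For $\F\in\IFS^1$ let
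$$A(\bi)=D_{\Pi\sigma\bi}f_{i_1},\qquad A_n(\bi)=A(\bi)A(\sigma\bi)\cdots A(\sigma^{n-1}\bi)=D_{\Pi\sigma^n\bi}f_{\bi|n}.$$
The \emph{singularity dimension} $\dim_S\F$ is the zero of the strictly decreasing function
$$s\mapsto\inf_{n\geq1}\frac1n\log\sum_{u\in\Sigma_n}\sup_{\bi\in[u]}\phi^s(A_n(\bi)).$$
By sub-additivity the infimum is also the limit. Each term is continuous in $\F$, so $\dim_S$ is upper semi-continuous on $\IFS^1$.

If $\mu$ is an ergodic invariant probability measure, the limits $\lambda_k=\lim_n\alpha_k(A_n(\bi))^{1/n}$ exist and are constant $\mu$-a.e. We call $\Lambda=\diag(\lambda_1,\ldots,\lambda_d)$ the \emph{Lyapunov matrix} of $\mu$. The \emph{Lyapunov dimension} $\dim_{L,\F}\mu$ is the solution $s$ of $h_\mu+\log\phi^s(\Lambda)=0$, where $h_\mu$ is the entropy.

\begin{thm}[{\cite[Theorems 1.1--1.3]{FS1}, \cite[Lemma 2.6]{FS2}}]\label{thm-FS}
Let $\F\in\IFS^1$. Then $\overline{\dim}_BK\leq\dim_S\F$, and $\overline{\dim}_P\Pi_*\mu\leq\dim_{L,\F}\mu$ for every ergodic $\mu$. The maximum of $\dim_{L,\F}\mu$ over ergodic $\mu$ exists and equals $\dim_S\F$. For a repeller of a $C^1$ map $T$ one has $\overline{\dim}_BK_T\leq\dim_ST$.
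\end{thm}

So only lower bounds have to be proved. We will use the following standard criterion.

\begin{lem}\label{lem-energy}
Let $(\nu^t)$ be a measurable family of measures on $\R^d$ of mass at most $1$, indexed by a finite measure space. Suppose that $0<s\leq d$ and
$$\int(\nu^t\times\nu^t)\{(x,y):|x-y|\leq\rho\}\,dt\leq C\rho^s\qquad(\rho>0).$$
Then for a.e.\ $t$, $\nu^t$ vanishes on all Borel sets of Hausdorff dimension less than $s$. If $s=d$, then $\nu^t\ll\Leb_d$ for a.e.\ $t$.
\end{lem}

\begin{proof}
Integration against $\rho^{-s'-1}d\rho$ shows that for $0<s'<s$, almost every $\nu^t$ has finite $s'$-energy. This gives the first assertion \cite[Chapter 8]{Mattila}. If $s=d$, Fatou's lemma gives $\liminf_{\rho\to0}\rho^{-d}\nu^t(B(x,\rho))<\infty$ for a.e.\ $t$ and $\nu^t$-a.e.\ $x$, and \cite[Theorem 2.12]{Mattila} applies.
\end{proof}

\subsection{Products of almost block diagonal matrices}
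Let $\Lambda=\diag(\lambda_1,\ldots,\lambda_d)$ with $1>\lambda_1\geq\cdots\geq\lambda_d>0$. Let $l_1>l_2>\cdots$ be its distinct eigenvalues and $V_1,V_2,\ldots$ the eigenspaces. For $v=\sum v_j$ with $v_j\in V_j$, put $\|v\|_*=\max_j|v_j|$. We call $k\in\{1,\ldots,d\}$ a \emph{gap} if $k=d$ or $\lambda_k>\lambda_{k+1}$. We call $\eps>0$ \emph{admissible} if $e^{4\eps}l_1<1$ and $e^{4\eps}l_{j+1}<l_j$ for all $j$. Let $\D(\Lambda,\eps)$ be the compact set of matrices $M$ which preserve every $V_j$ and satisfy
$$e^{-\eps}l_j|v|\leq|Mv|\leq e^{\eps}l_j|v|\qquad(v\in V_j).$$
The next result is the Oseledets--Pesin reduction theorem, applied to the cocycle $A^{-1}$.

\begin{thm}[{\cite[Theorem S.2.10]{KH}}]\label{thm-OP}
Let $S$ be an invertible ergodic transformation of a Lebesgue probability space, and let $A$ be a measurable $GL_d(\R)$-valued function with $\|A^{\pm1}\|$ bounded. Let $\Lambda$ be the Lyapunov matrix of the products $A(x)\cdots A(S^{n-1}x)$. For every $\eps>0$ there is a measurable $GL_d(\R)$-valued function $R$ such that, almost everywhere,
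$$R(x)A(x)R(Sx)^{-1}\in\D(\Lambda,\eps)\qquad\text{and}\qquad\lim_{n\to\pm\infty}\frac1n\log\|R(S^nx)^{\pm1}\|=0.$$
\end{thm}

\begin{lem}\label{lem-cone}
Let $\eps$ be admissible. There is an open set $\U=\U(\Lambda,\eps)\subset GL_d(\R)$ containing $\D(\Lambda,\eps)$ such that the following hold whenever $M_1,\ldots,M_n\in\U$ and $P_m=M_m\cdots M_1$.
\begin{itemize}
\item[(i)] For each gap $k$, the upper left $k\times k$ minor of $P_n$ has modulus at least $e^{-2d\eps n}\phi^k(\Lambda)^n$. Moreover $\phi^s(P_n)\geq e^{-2d\eps n}\phi^s(\Lambda)^n$ for $0\leq s\leq d$.
\item[(ii)] If $\|v\|_*\leq1$ and $1\leq m\leq n$, then
$$\|P_nv\|_*\leq(e^{2\eps}\lambda_1)^n\qquad\text{and}\qquad\|P_mv\|_*\leq e^{4\eps m}\|P_nv\|_*^{m/n}.$$
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\omega$ be the exterior product of the first $k$ coordinate vectors. For $M\in\D(\Lambda,\eps)$, the map $\wedge^kM$ multiplies $\omega$ by a number of modulus $\phi^k(M)\geq e^{-d\eps}\phi^k(\Lambda)$. It preserves $\omega^\perp$, and its norm there is at most $e^{-2\eps}\phi^k(M)$. Hence for $M$ close enough to $\D(\Lambda,\eps)$, the map $\wedge^kM$ preserves the cone $\{a\omega+w:w\perp\omega,\ |w|\leq|a|\}$, and on this cone it multiplies $|a|$ by at least $e^{-2d\eps}\phi^k(\Lambda)$. Iterating from $\omega$ gives the bound on the minor. The bound on $\phi^s$ follows when $s$ is $0$ or a gap. It extends to all $s$, since between consecutive such values $\log\phi^s(P_n)$ is concave and $\log\phi^s(\Lambda)$ is affine.

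(ii) For $v\neq0$ let $j(v)$ be the least $j$ with $|v_j|=\|v\|_*$. If $M$ is close enough to $\D(\Lambda,\eps)$, then
$$|(Mv)_{j(v)}|\geq e^{-2\eps}l_{j(v)}\|v\|_*,\qquad|(Mv)_j|\leq e^{2\eps}l_j\|v\|_*\quad\text{for all }j.$$
By admissibility $j(Mv)\leq j(v)$, and
$$e^{-2\eps}l_{j(v)}\leq\|Mv\|_*/\|v\|_*\leq e^{2\eps}l_{j(Mv)}.$$
This gives the first inequality. It also shows that the ratios $a_p=\|P_pv\|_*/\|P_{p-1}v\|_*$ satisfy $a_p\leq e^{4\eps}a_{p'}$ for $p<p'$. Hence $(a_1\cdots a_m)^{1/m}\leq e^{4\eps}(a_1\cdots a_n)^{1/n}$, which implies the second inequality.
\end{proof}

We write $\U^n$ for the open set of products of $n$ elements of $\U$. A $C^1$ map $g$ is \emph{modelled on} a set $\mathcal K$ of matrices if, for all $x,y$ in its domain, $D_xg\in\mathcal K$ and $g(x)-g(y)=M(x-y)$ for some $M\in\mathcal K$. A composition is modelled on the product of the corresponding sets. By integration along segments, a map on a convex domain is modelled on any closed convex set containing its differentials.

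\section{The proof of Theorem \ref{thm-ae}(i)}\label{S-3}

Fix a local translational family and put $\alpha=\min\{1,r-1\}$. The differentials $Df_i^t$ are $\alpha$-H\"older with a constant independent of $t$. Both $\Pi^t\bi$ and $A^t(\bi)$ are continuous on $\Omega^*\times\Sigma$.

\begin{de}
A compact set $\Omega'\subset\Omega^*$ is \emph{uniform} if there are $0<\theta_0\leq\theta<1$, $c_0>0$ and $J\in\N$ with $4\theta^{J+1}\leq(1-\theta)^2$ such that for all $t\in\Omega'$:
\begin{itemize}
\item[(U1)] $\F^t$ satisfies \eqref{e-lip}, and $B(x,c_0)\subset Z$ for every $x\in K^t$;
\item[(U2)] $|\Pi^t\ba-\Pi^t\bb|\geq c_0$ for all distinct periodic $\ba,\bb\in\Sigma$ with periods at most $J$.
\end{itemize}
\end{de}

We shall see that countably many uniform sets cover almost all of $\Omega^*$. Given a uniform set $\Omega'$, fix an integer $L\geq2$ with $\theta^{L-1}\leq\theta_0$. For $\Lambda$ as in Section \ref{S-2} and an admissible $\eps$, let $G_n=G_n(\Lambda,\eps)$ be the closed set of $(t,\bi)\in\Omega'\times\Sigma$ such that
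\begin{itemize}
\item[(G1)] $|\Pi^t\sigma^p\bi-\Pi^t\sigma^m\bi|\geq e^{-\eps n}$ for $0\leq p<m\leq Ln$;
\item[(G2)] there are matrices $R_0,\ldots,R_n$ with $\|R_p^{\pm1}\|\leq e^{\eps n}$ such that $R_pA^t(\sigma^p\bi)R_{p+1}^{-1}\in\D(\Lambda,\eps)$ for $0\leq p<n$.
\end{itemize}
The following estimate takes the place of the GTC.

\begin{pro}\label{pro-key}
There is $C_0=C_0(d,r)$ with the following property. Given $\Omega'$, $\Lambda$ and $\eps$ as above, there is $n_0$ such that whenever $|\bi\wedge\bj|=n\geq n_0$, $\rho>0$ and $0\leq s\leq d$,
\begin{equation}\label{e-key}
\eta\big\{t:\ (t,\bi),(t,\bj)\in G_n,\ |\Pi^t\bi-\Pi^t\bj|\leq\rho\big\}\leq e^{C_0\eps n}\phi^s(\Lambda)^{-n}\rho^s.
\end{equation}
\end{pro}

\subsection{Recurrence of typical orbits}
The aim of this subsection is to show that (G1) is typical.

\begin{lem}\label{lem-per}
For $\eta$-a.e.\ $t\in\Omega^*$, the map $\Pi^t$ is injective on the periodic sequences. Consequently, countably many uniform sets cover $\Omega^*$ up to a null set.
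\end{lem}

\begin{proof}
Suppose that $\Pi^t\ba=\Pi^t\bb$ for distinct periodic $\ba,\bb$. As the maps are injective, we may delete the common prefix and assume $a_1\neq b_1$. Let $x_1,\ldots,x_N$ be the distinct points among $\Pi^t\sigma^p\ba$ and $\Pi^t\sigma^p\bb$, $p\geq0$. Each of them has the form $f_i^t(x_k)$, and $\Pi^t\ba$ has this form for two values of $i$. So there are $N+1$ distinct pairs $(i,k)$ with
$$f_i^t(x_k)=x_{l(i,k)}$$
for some index $l(i,k)$. Choose $q$ so that the $x_k$ are more than $4\cdot2^{-q}$ apart, and choose $z_k\in Y_q$ with $|x_k-z_k|\leq2^{-q}$. Then $\psi(2^q(x_k-z_{k'}))$ is $1$ for $k=k'$ and $0$ otherwise. Let $g_i$ be obtained from $f_i^t$ by setting the $N+1$ coordinates $t_{i,q,z_k}$ equal to zero. For each of our pairs,
$$t_{i,q,z_k}=x_{l(i,k)}-g_i(x_k).$$
Once the other coordinates are fixed, this confines a vector of $\R^{d(N+1)}$ to a Lipschitz image of $Z^N\subset\R^{dN}$, which is a null set. There are countably many choices of $N$, $q$, $(z_k)$, the pairs and $l(\cdot,\cdot)$. Fubini's theorem gives the first assertion.

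The set $\Omega^*$ is open in the compact metrizable space $\Omega$, so it is a countable union of compact sets. On each of them (U1) holds with uniform constants. Fixing $J$ and imposing (U2) with $c_0=1/k$ for large $k\in\N$ gives the second assertion.
\end{proof}

From now on $\Omega'$ is a fixed uniform set. We say that $\gamma=(i,q,z)\in\Gamma$ has \emph{generation} $q$, and that it is \emph{attached to} $(t,\bb,m)$ if $i=b_{m+1}$ and $|\Pi^t\sigma^{m+1}\bb-z|\leq2^{-q}$. Such a $\gamma$ exists in every generation. A \emph{$\gamma$-slice} of a set $E\subset\Omega$ is a subset of $\R^d$ obtained from $E$ by fixing all coordinates except $t_\gamma$.

\begin{lem}\label{lem-move}
Let $t,t'\in\Omega'$ differ only in the coordinate $\gamma=(i,q,z)$, and suppose that $v=t'_\gamma-t_\gamma$ satisfies $|v|\leq(1-\theta)2^{-q}$. For $\ba\in\Sigma$ put $x_p=\Pi^t\sigma^p\ba$ and $x'_p=\Pi^{t'}\sigma^p\ba$. There are numbers $e_p(\ba)\in[0,1]$ such that
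\begin{equation}\label{e-move}
x'_p=f^t_{a_{p+1}}(x'_{p+1})+e_p(\ba)v,\qquad|x'_p-x_p-e_p(\ba)v|\leq|v|\sum_{k\geq1}\theta^ke_{p+k}(\ba).
\end{equation}
If $\gamma$ is attached to $(t,\bb,m)$, then $e_m(\bb)=1$, and $e_p(\ba)=0$ unless
$$a_{p+1}=b_{m+1}\quad\text{and}\quad|x_p-\Pi^t\sigma^m\bb|\leq5\cdot2^{-q}.$$
\end{lem}

\begin{proof}
Put $e_p(\ba)=\psi(2^q(x'_{p+1}-z))$ if $a_{p+1}=i$, and $e_p(\ba)=0$ otherwise. The identity in \eqref{e-move} follows from \eqref{e-family}. It gives $|x_p'-x_p-e_p(\ba)v|\leq\theta|x'_{p+1}-x_{p+1}|$, and iteration yields the inequality. In particular $|x'_p-x_p|\leq2^{-q}$ for all $p$ and $\ba$.

Let $\gamma$ be attached to $(t,\bb,m)$. Then $|\Pi^{t'}\sigma^{m+1}\bb-z|\leq2\cdot2^{-q}$, so $e_m(\bb)=1$. If $e_p(\ba)\neq0$, then $a_{p+1}=i$ and $|x'_{p+1}-z|\leq3\cdot2^{-q}$. Hence $|x_{p+1}-\Pi^t\sigma^{m+1}\bb|\leq5\cdot2^{-q}$, and it remains to apply $f^t_i$.
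\end{proof}

The next lemma is the reason why no norm condition is needed.

\begin{lem}\label{lem-trans}
There is $C>0$ such that for all $\ba,\bb\in\Sigma$ with $a_1\neq b_1$ and all $\rho>0$,
$$\eta\{t\in\Omega':|\Pi^t\ba-\Pi^t\bb|\leq\rho\}\leq C\rho^d.$$
\end{lem}

\begin{proof}
Fix $q$ with $13\cdot2^{-q}<(1-\theta)c_0$. We may assume $\rho\leq2^{-q}$. Let $E$ be the set in question, let $t\in E$, and write $x_p=\Pi^t\sigma^p\ba$. Call $p\in\{1,\ldots,J\}$ a \emph{return} of $\ba$ if $|x_p-x_0|\leq6\cdot2^{-q}$, and define returns of $\bb$ in the same way. If $p$ is a return of $\ba$, the fixed point $w=\Pi^t((\ba|p)^\infty)$ of $f^t_{\ba|p}$ satisfies $|x_0-w|\leq\theta|x_p-w|$. Thus $|x_0-w|\leq6\cdot2^{-q}/(1-\theta)$. The same applies to $\bb$. By (U2), all returns of $\ba$ and of $\bb$ therefore give one and the same periodic sequence.

This has two consequences. Since $a_1\neq b_1$, one of $\ba,\bb$ has no return; say it is $\bb$. Also, if $p<p'$ are returns of $\ba$, then $(\ba|p)^\infty=(\ba|p')^\infty$ forces $a_{p+1}=a_1$. So at most one return $p$ of $\ba$ has $a_{p+1}=b_1$.

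Let $\gamma$ be of generation $q$ and attached to $(t,\bb,0)$, and let $t'$ and $v$ be as in Lemma \ref{lem-move}. Then $e_0(\bb)=1$ and $e_0(\ba)=0$. For $1\leq p\leq J$, all $e_p(\bb)$ vanish and at most one $e_p(\ba)$ is non-zero. By \eqref{e-move},
$$\big|(\Pi^{t'}\bb-\Pi^{t'}\ba)-(\Pi^t\bb-\Pi^t\ba)\big|\geq\Big(1-\theta-\frac{2\theta^{J+1}}{1-\theta}\Big)|v|\geq\frac{1-\theta}2|v|.$$
If $t'\in E$ as well, then $|v|\leq4\rho/(1-\theta)$.

We have thus covered $E$ by Borel sets $E_\gamma$, with $\gamma$ of generation $q$, such that each $\gamma$-slice of $E_\gamma$ meets any set of diameter $(1-\theta)2^{-q}$ in a set of diameter $O(\rho)$. As $q$ is fixed, Fubini's theorem completes the proof.
\end{proof}

\begin{lem}\label{lem-sep}
Let $\mu$ be ergodic with entropy $h>0$. For $(\eta\times\mu)$-a.e.\ $(t,\bi)\in\Omega'\times\Sigma$,
$$\lim_{n\to\infty}\frac1n\log\min_{0\leq p<m\leq n}|\Pi^t\sigma^p\bi-\Pi^t\sigma^m\bi|=0.$$
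\end{lem}

\begin{proof}
Put $D_n(\bi)=\max_{0\leq p<m\leq n}|\sigma^p\bi\wedge\sigma^m\bi|$. We first check that $D_n=o(n)$ almost surely. Let $0<\eps<1$ and $k=\lceil\eps n\rceil$. Let $H_n$ be the set of $\bi$ with $|\log\mu[\bi|m]+hm|\leq h\eps n/3$ for all $m\leq2n$. By the Shannon--McMillan--Breiman theorem, a.e.\ $\bi$ lies in $H_n$ for all large $n$. If $p<m$ and $|\sigma^p\bi\wedge\sigma^m\bi|\geq k$, then $\bi|(m+k)$ is determined by $p$ and $\bi|m$. For $\bi\in H_n$ there are at most $e^{hm+h\eps n/3}$ possible words $\bi|m$, while $\mu[\bi|(m+k)]\leq e^{-h(m+k)+h\eps n/3}$. Hence
$$\mu(H_n\cap\{D_n\geq k\})\leq n^2e^{-h\eps n/3},$$
and the claim follows from the Borel--Cantelli lemma.

Fix $\bi$ with $D_n=o(n)$. By Lemma \ref{lem-trans} and the Borel--Cantelli lemma, for a.e.\ $t\in\Omega'$ there is $c>0$ such that $|\Pi^t\sigma^p\bi-\Pi^t\sigma^m\bi|\geq cm^{-3}$ whenever $p<m$ and $i_{p+1}\neq i_{m+1}$. For arbitrary $p<m\leq n$ we delete the common prefix of $\sigma^p\bi$ and $\sigma^m\bi$, and obtain the lower bound $c\,\theta_0^{D_n}(n+D_n)^{-3}$.
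\end{proof}

\subsection{Proof of Proposition \ref{pro-key}}
Let $E$ be the set in \eqref{e-key}. Put
$$\delta=e^{-\eps n},\qquad\zeta=e^{-3\eps n/\alpha},$$
and let $q$ be the least integer with $5\cdot2^{-q}<\theta_0\delta/2$. Throughout, $n$ is large, independently of $\bi,\bj,\rho,s$. In particular $2^q\leq e^{2\eps n}$, $\zeta\leq(1-\theta)2^{-q}$ and $2\zeta<c_0$. If $\rho>\delta/2$ and $C_0\geq2d$, the right-hand side of \eqref{e-key} is at least $1$. So we assume $\rho\leq\delta/2$. For a parameter $t$ write $x_p=\Pi^t\sigma^p\bi$ and $y_p=\Pi^t\sigma^p\bj$; primes refer to a parameter $t'$.

\smallskip
{\sl Step 1. Choice of a coordinate.} For $t\in E$, let $m=m(t)$ be the largest integer in $[0,n]$ with $|x_m-y_m|\leq\delta/2$. By (G1),
\begin{equation}\label{e-far}
|y_p-y_m|\geq\delta,\qquad|x_p-y_m|\geq\delta/2\qquad(0\leq p\leq Ln,\ p\neq m).
\end{equation}
If $m<n$, then $i_{m+1}=j_{m+1}$ and $|x_{m+1}-y_{m+1}|>\delta/2$. Therefore
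\begin{equation}\label{e-alt}
\text{either}\quad|x_m-y_m|>\theta_0\delta/2\quad\text{or}\quad i_{m+1}\neq j_{m+1}.
\end{equation}
For $\gamma$ of generation $q$, let $E_{m,\gamma}$ be the Borel set of $t\in E$ such that $m(t)=m$ and $\gamma$ is attached to $(t,\bj,m)$. These $O(n2^{qd})$ sets cover $E$. Cut a $\gamma$-slice of $E_{m,\gamma}$ into $O(\zeta^{-d})$ Borel pieces of diameter at most $\zeta$, and let $S$ be a non-empty piece.

\smallskip
{\sl Step 2. The effect of this coordinate.} Let $t,t'$ be parameters corresponding to points of $S$, and let $v=t'_\gamma-t_\gamma$. By Lemma \ref{lem-move}, \eqref{e-far} and \eqref{e-alt}, we have $e_m(\bj)=1$, and all the other numbers $e_p(\bi)$, $e_p(\bj)$ with $p\leq Ln$ vanish. Hence \eqref{e-move} gives
\begin{equation}\label{e-ym}
|y'_m-y_m-v|\leq\frac{\theta^{(L-1)n}}{1-\theta}|v|\leq\frac{|v|}2,\qquad y'_0=f^t_{\bj|m}(y'_m).
\end{equation}
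Note that the last map is taken at $t$, not at $t'$. It follows that $|y'_0-y_0|\geq\theta_0^n|v|/2$. By the choice of $L$,
$$|x'_0-x_0|\leq\frac{\theta^{Ln}}{1-\theta}|v|\leq\frac12|y'_0-y_0|.$$
Since $t,t'\in E$, we also have $|y'_0-y_0|\leq2\rho+|x'_0-x_0|$. Thus $|y'_0-y_0|\leq4\rho$.

Now fix $t$. We have shown that $t'_\gamma\mapsto y'_m$ maps $S$ into
$$Y=\{y\in B(y_m,2\zeta):|f^t_{\bj|m}(y)-y_0|\leq4\rho\}.$$
As \eqref{e-ym} holds for every pair of points of $S$, this map has a $2$-Lipschitz inverse. So $\Leb_d(S)\leq2^d\Leb_d(Y)$.

\smallskip
{\sl Step 3. The volume of $Y$.} Let $R_p$ be given by (G2) for $(t,\bj)$. For $p<m$, the map $f^t_{j_{p+1}}$ sends $B(y_{p+1},2\zeta)$ into $B(y_p,2\zeta)$, and on the former ball its differential is within $O(\zeta^\alpha)$ of $A^t(\sigma^p\bj)$. Since $e^{2\eps n}\zeta^\alpha=e^{-\eps n}$, the map $R_p\circ f^t_{j_{p+1}}\circ R_{p+1}^{-1}$ on $R_{p+1}B(y_{p+1},2\zeta)$ is modelled on $\U(\Lambda,\eps)$. Consequently
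$$g=R_0\circ f^t_{\bj|m}\circ R_m^{-1}$$
is modelled on $\U^m$ on the convex set $R_mB(y_m,2\zeta)$, whose diameter is at most $1$. It maps $R_mY$ into a ball of radius $4\rho e^{\eps n}$.

Let $k$ be a gap. By Lemma \ref{lem-cone}(i), on each plane parallel to $\R^k\times\{0\}$ the first $k$ components of $g$ form an injective map whose Jacobian has modulus at least $e^{-2d\eps n}\phi^k(\Lambda)^n$. By a change of variables on each plane and Fubini's theorem,
$$\Leb_d(Y)\leq e^{d\eps n}\Leb_d(R_mY)\leq8^de^{4d\eps n}\phi^k(\Lambda)^{-n}\rho^k.$$
This bound is trivially true for $k=0$. Between consecutive such values of $k$, the logarithm of $\phi^s(\Lambda)^{-n}\rho^s$ is affine in $s$. So the bound holds with any $s\in[0,d]$ in place of $k$.

\smallskip
{\sl Step 4. Summation.} The density of $t_\gamma$ is $O(2^{(r+2)qd})$. Summing over the pieces and the pairs $(m,\gamma)$ gives
$$\eta(E)=O\big(n\,2^{(r+3)qd}\,\zeta^{-d}\,e^{4d\eps n}\big)\,\phi^s(\Lambda)^{-n}\rho^s.$$
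This proves \eqref{e-key} with $C_0=d(2r+11+3/\alpha)$. \qed

\subsection{Proof of Theorem \ref{thm-ae}(i)}
Let $h$ be the entropy of $\mu$ and $\Lambda^t$ its Lyapunov matrix for $\F^t$. By Theorem \ref{thm-FS} we may assume $h>0$, so $\mu$ has no atoms. Fix a uniform set $\Omega'$ and a rational $s\in(0,d]$. By Theorem \ref{thm-FS} and Lemma \ref{lem-per}, it suffices to prove that
\begin{equation}\label{e-goal}
\underline{\dim}_H\Pi^t_*\mu\geq s,\qquad\text{and}\qquad\Pi^t_*\mu\ll\Leb_d\ \text{ if }s=d,
\end{equation}
for a.e.\ $t\in\Omega'$ with $h+\log\phi^s(\Lambda^t)>0$.

For each $\Lambda$ with $h+\log\phi^s(\Lambda)>0$, choose an admissible $\eps$ such that
\begin{equation}\label{e-eps}
h+\log\phi^s(\Lambda)>(C_0+2)\eps.
\end{equation}
Let $\mathcal N$ be the set of $\Lambda'$ with $|\log(\lambda'_k/\lambda_k)|<\eps/2$ for all $k$. Countably many of these neighborhoods cover all the matrices under consideration. So we fix one, and prove \eqref{e-goal} for a.e.\ $t\in\Omega'$ with $\Lambda^t\in\mathcal N$.

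For such $t$ every gap of $\Lambda$ is a gap of $\Lambda^t$, and $\D(\Lambda^t,\eps/2)\subset\D(\Lambda,\eps)$. Theorem \ref{thm-OP}, applied on the two-sided shift, shows that $\mu$-a.e.\ $\bi$ satisfies (G2) for all large $n$. Put
$$E^t_N=\{\bi:\ (t,\bi)\in G_n\text{ and }\mu[\bi|n]\leq e^{-(h-\eps)n}\text{ for all }n\geq N\}.$$
Using also Lemma \ref{lem-sep} and the Shannon--McMillan--Breiman theorem, we see that $\mu(E_N^t)\to1$ for a.e.\ $t\in\Omega'$ with $\Lambda^t\in\mathcal N$.

Fix $N\geq n_0$ and $w\in\Sigma_N$, and let $\nu^t$ be the image under $\Pi^t$ of $\mu$ restricted to $[w]\cap E^t_N$. The pairs $(\bi,\bj)$ with $|\bi\wedge\bj|=n$ and $\mu[\bi|n]\leq e^{-(h-\eps)n}$ have $(\mu\times\mu)$-measure at most $e^{-(h-\eps)n}$. By Fubini's theorem, Proposition \ref{pro-key} and \eqref{e-eps},
$$\int_{\Omega'}(\nu^t\times\nu^t)\{|x-y|\leq\rho\}\,d\eta(t)\leq\sum_{n\geq N}e^{-(h-\eps)n}e^{C_0\eps n}\phi^s(\Lambda)^{-n}\rho^s\leq\rho^s\sum_{n\geq N}e^{-\eps n}.$$
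We apply Lemma \ref{lem-energy}, sum over $w$ and let $N\to\infty$. This gives \eqref{e-goal}. \qed

\section{Dominated subsystems and generic IFSs}\label{S-4}

In this section we prove Theorems \ref{thm-ae}(ii) and \ref{thm-gen}. For an IFS on a closed ball $B$ we take $Z=Q=B$.

\begin{de}
Let $\eps$ be admissible for $\Lambda$. A $C^1$ IFS $\G=\{g_w\}_{w\in W}$ on a closed ball $B$ has \emph{type $(\Lambda,\eps,N)$} if there is $R\in GL_d(\R)$ such that all the maps $R\circ g_w\circ R^{-1}$ on $RB$ are modelled on a compact subset of $\U(\Lambda,\eps)^N$.
\end{de}

Since $\U^N$ is open and $B$ is convex, this property persists, with the same $R$, under $C^1$-small perturbations. An IFS made of $b$-fold compositions of the $g_w$ has type $(\Lambda,\eps,bN)$. Let $\nu_W$ denote the uniform Bernoulli measure on $W^\N$. By Lemma \ref{lem-cone}(i), for $0\leq s\leq d$,
\begin{equation}\label{e-sub}
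\frac1N\log\#W+\log\phi^s(\Lambda)>2d\eps\quad\Longrightarrow\quad\dim_{L,\G}\nu_W>s.
\end{equation}

We need two propositions. The first is a version of the horseshoe construction of Katok \cite{Katok} and of Cao, Pesin and Zhao \cite{CPZ}. We prove it in the form required here.

\begin{pro}\label{pro-sub}
Let $\F\in\IFS^r$ with $r>1$, and let $\mu$ be ergodic with entropy $h>0$ and Lyapunov matrix $\Lambda$. Let $\eps\in(0,h)$ be admissible. There is a closed ball $B\subset Z$ such that for infinitely many $N$, some $W\subset\Sigma_N$ with $\#W\geq e^{(h-\eps)N}$ gives an IFS $\{f_w\}_{w\in W}$ on $B$ of type $(\Lambda,\eps,N)$.
\end{pro}

\begin{pro}\label{pro-stable}
Let $\G=\{g_w\}_{w\in W}$ have type $(\Lambda,\eps,N)$ and coding map $\Pi$, and suppose that $\underline{\dim}_H\Pi_*\nu_W\geq s$. Let
$$0<s'<s\cdot\frac{\log(1/\lambda_1)-2\eps}{\log(1/\lambda_1)+2\eps}.$$
Then the attractor of every IFS sufficiently $C^1$-close to $\G$ has Hausdorff dimension at least $s'$.
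\end{pro}

\begin{proof}[Proof of Theorem \ref{thm-ae}(ii), assuming Proposition \ref{pro-sub}]
For $W\subset\Sigma_N$ with $\#W\geq2$, regard $\nu_W$ as a measure on $\Sigma$ and put $\mu_W=\frac1N\sum_{j=0}^{N-1}\sigma^j_*\nu_W$. This measure is ergodic, its entropy is $\frac1N\log\#W$, and $\nu_W\ll\mu_W$. So its Lyapunov dimension for an IFS $\{f_i\}$ equals that of $\nu_W$ for $\{f_w\}_{w\in W}$. Call an IFS \emph{typical} if it is $C^r$ for some $r>1$ and the conclusion of Theorem \ref{thm-ae}(i) holds for each of the countably many $\mu_W$. Then $\F^t$ is typical for a.e.\ $t\in\Omega^*$.

Let $\F$ be any typical IFS, and let $0<s<\dim_S\F$ with $s\leq d$. By Theorem \ref{thm-FS} there is an ergodic $\mu$ with $h+\log\phi^s(\Lambda)>0$. For every sufficiently small $\eps$, Proposition \ref{pro-sub} and \eqref{e-sub} give a subsystem $\{f_w\}_{w\in W}$ of type $(\Lambda,\eps,N)$ with $\dim_{L,\F}\mu_W>s$. Therefore
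\begin{equation}\label{e-typ}
\underline{\dim}_H\Pi_*\nu_W\geq\dim\Pi_*\mu_W\geq s,
\end{equation}
and $\Pi_*\mu_W\ll\Leb_d$ if $s=d$. These measures are carried by $K$. Together with Theorem \ref{thm-FS}, this proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gen}, assuming Propositions \ref{pro-sub} and \ref{pro-stable}]
Let $\mathcal O_k$ be the interior in $\IFS^1$ of the set where $\dim_HK>\min\{d,\dim_S\F\}-1/k$. By Theorem \ref{thm-FS}, it suffices to show that the open set $\mathcal O_k\cap\IFS^r$ is dense in $\IFS^r$.

Let $\F$ be typical. Apply Proposition \ref{pro-stable} to the subsystems in \eqref{e-typ}, let $\eps\to0$, and then let $s\to\min\{d,\dim_S\F\}$. Writing $K'$ for the attractor of $\F'$, we obtain
$$\liminf_{\F'\to\F\text{ in }C^1}\dim_HK'\geq\min\{d,\dim_S\F\}.$$
As $\dim_S$ is upper semi-continuous, $\F\in\mathcal O_k$.

For $1<r<\infty$, typical systems are dense in $\IFS^r$ because $\kappa$ may be taken arbitrarily small. The case $r=1$ follows since $\IFS^2$ is dense in $\IFS^1$. For $r=\infty$, take any integer $r'\geq2$. A given smooth IFS can be approximated in $C^{r'}$ by a typical one, and the latter can be approximated in $C^{r'}$ by a smooth IFS without leaving $\mathcal O_k$.
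\end{proof}

\subsection{Proof of Proposition \ref{pro-sub}}
Let $\hat\mu$ be the extension of $\mu$ to the two-sided shift, on which $\Pi$ and $A$ are defined through the positive coordinates. Let $R$ be given by Theorem \ref{thm-OP}. Put $\alpha=\min\{1,r-1\}$ and choose $\eps'>0$ with $e^{2\eps'}\theta^\alpha\leq1$. There are $C>0$ and a set $E_0$ of positive measure on which
\begin{equation}\label{e-block}
\|R(\sigma^p\bi)^{\pm1}\|\leq Ce^{\eps'|p|}\quad(p\in\mathbb Z),\qquad\mu[\bi|n]\leq Ce^{-(h-\eps/2)n}\quad(n\geq1).
\end{equation}
Pick $(z_0,R_*)$ in the support of the image of $\hat\mu|_{E_0}$ under $(\Pi,R)$; the matrix $R_*$ is invertible by \eqref{e-block}. For small $\rho>0$ set
$$B=B(z_0,2\rho),\qquad E=\{\bi\in E_0:|\Pi\bi-z_0|\leq\rho,\ \|R(\bi)-R_*\|\leq\rho\}.$$
By ergodicity, $\hat\mu(E\cap\sigma^{-N}E)\geq\hat\mu(E)^2/2>0$ for infinitely many $N$. For such $N$ put $W=\{\bi|N:\bi\in E\cap\sigma^{-N}E\}$. By \eqref{e-block}, $\#W\geq e^{(h-\eps)N}$ when $N$ is large.

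Let $w=\bi|N$ with $\bi\in E\cap\sigma^{-N}E$, and put $B_p=B(\Pi\sigma^p\bi,3\rho\theta^{N-p})$ for $0\leq p\leq N$. These balls lie in $Z$ if $\rho$ is small. We have $B\subset B_N$ and $f_{i_{p+1}}(B_{p+1})\subset B_p$, and $B_0\subset\inte B$ for large $N$. So the maps $f_w$ form an IFS on $B$.

On $B_{p+1}$ the differential of $f_{i_{p+1}}$ is within $O((\rho\theta^{N-p})^\alpha)$ of $A(\sigma^p\bi)$. Since $\sigma^N\bi\in E_0$,
$$\|R(\sigma^p\bi)\|\,\|R(\sigma^{p+1}\bi)^{-1}\|\leq C^2e^{2\eps'(N-p)}.$$
Hence $R(\sigma^p\bi)\circ f_{i_{p+1}}\circ R(\sigma^{p+1}\bi)^{-1}$ is modelled on a closed $O(\rho^\alpha)$-neighborhood of $\D(\Lambda,\eps)$, with a constant independent of $N$, $p$ and $\bi$. This remains true after $R(\bi)$ and $R(\sigma^N\bi)$ are replaced by $R_*$. For small $\rho$ the neighborhood is a compact subset of $\U$. Composing these $N$ maps gives $R_*\circ f_w\circ R_*^{-1}$, as required. \qed

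\subsection{Proof of Proposition \ref{pro-stable}}
The idea is to measure, at a single scale, how much the position of a point reveals about each letter of its code. Lemma \ref{lem-cone}(ii) then transfers this information to all smaller scales.

Write $\nu=\nu_W$, $h=\frac1N\log\#W$, $a=\log(1/\lambda_1)-2\eps$ and $a'=a+4\eps$. In this proof $\sigma$ is the shift on $W^\N$ and distances are measured in $\|\cdot\|_*$. After a linear change of coordinates, $R$ is the identity and $\diam B\leq1$. Choose $s_1<s$ and an integer $J\geq2$ with
\begin{equation}\label{e-J}
s_1aJ-h>s'a'J.
\end{equation}
Replacing $W$ by $W^b$ changes neither the attractors, nor $\Pi_*\nu$, nor $h$. So we may assume that $N$ is as large as we wish.

\smallskip
{\sl Step 1. One scale.} Put $\delta=e^{-aNJ}$ and fix $z\in B$. For $\bw\in W^\N$ let $X(\bw)$ be the cube of the grid of mesh $\delta$ which contains $g_{\bw|J}(z)$. By Lemma \ref{lem-cone}(ii), this point is within $\delta$ of $\Pi\bw$. So $\nu\{X=X(\bw)\}$ is at most the $\Pi_*\nu$-measure of a ball of radius $O(\delta)$ about $\Pi\bw$. By Fatou's lemma, the Shannon entropy of $X$ satisfies $H(X)\geq s_1aNJ$ for large $N$.

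For $0\leq j<J$, let $p_j(w\mid u,x)$ be the $\nu$-probability that $w_{j+1}=w$ given $\bw|j=u$ and $X=x$. If the condition has probability zero, take the uniform distribution. Put
$$I_j(\bw)=\log\big(\#W\cdot p_j(w_{j+1}\mid w_1\ldots w_j,X(\bw))\big).$$
This is a real-valued function of $\bw|J$. As $X$ is also a function of $\bw|J$, the chain rule for entropy gives
$$\sum_{j=0}^{J-1}\int I_j\,d\nu=J\log\#W-H(w_1,\ldots,w_J\mid X)=H(X).$$
Moreover $I_0\leq hN$. Set $C_1=12^d$. By \eqref{e-J} we can fix $N$ so large that
\begin{equation}\label{e-I}
I:=\sum_{j=1}^{J-1}\int I_j\,d\nu\geq s'a'NJ+J\log C_1+1.
\end{equation}

\smallskip
{\sl Step 2. All scales.} Let $\G'$ be so close to $\G$ that it has the same type, with the same $R$, and that its coding map $\Pi'$ is uniformly within $\delta$ of $\Pi$. For $n\geq1$ put $\rho_n=e^{-a'NJn}$ and
$$S_n(\bw)=\sum_{k=1}^{(J-1)n}I_{j(k)}(\sigma^{k-j(k)}\bw),\qquad j(k)=\lceil k/n\rceil.$$
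We claim that for every Borel set $E\subset W^\N$,
\begin{equation}\label{e-claim}
\diam\Pi'(E)\leq\rho_n\quad\Longrightarrow\quad\int_Ee^{S_n}\,d\nu\leq C_1^{Jn}.
\end{equation}

Let $1\leq k\leq(J-1)n$, $j=j(k)$, $u\in W^k$ and $\bw,\bw'\in E\cap[u]$. Put $v=\Pi'\sigma^k\bw-\Pi'\sigma^k\bw'$. In the notation of Lemma \ref{lem-cone}, there is a sequence of $kN$ matrices in $\U$ with
$$P_{jN}v=\Pi'\sigma^{k-j}\bw-\Pi'\sigma^{k-j}\bw',\qquad P_{kN}v=\Pi'\bw-\Pi'\bw'.$$
Since $j/k\geq1/n$, part (ii) of that lemma gives
$$\|P_{jN}v\|_*\leq e^{4\eps NJ}\rho_n^{1/n}=\delta.$$
The points defining $X(\sigma^{k-j}\bw)$ and $X(\sigma^{k-j}\bw')$ are therefore within $5\delta$ of each other. So the set $\mathcal X_u=\{X(\sigma^{k-j}\bw):\bw\in E\cap[u]\}$ has at most $C_1$ elements. Define
$$F_k(u,w)=\#W\sum_{x\in\mathcal X_u}p_j(w\mid u_{k-j+1}\ldots u_k,x).$$
On $E$ we have $e^{S_n(\bw)}\leq\prod_kF_k(\bw|k,w_{k+1})$. For every $u$, the average of $F_k(u,w)$ over $w\in W$ is at most $C_1$. Integrating out the letters from the last to the first proves \eqref{e-claim}.

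\smallskip
{\sl Step 3. Conclusion.} For each $j\in\{1,\ldots,J-1\}$, the indices with $j(k)=j$ form the interval $(j-1)n<k\leq jn$. By Birkhoff's theorem, $S_n/n\to I$ almost everywhere. Choose $n_1$ and a set $E_1$ of positive measure on which $S_n\geq n(I-1)$ for all $n\geq n_1$. By \eqref{e-claim} and \eqref{e-I}, the measure $\Pi'_*(\nu|_{E_1})$ gives mass at most
$$e^{-n(I-1)}C_1^{Jn}\leq\rho_n^{s'}$$
to every Borel set of diameter at most $\rho_n$, $n\geq n_1$. As $(\rho_n)$ is a geometric sequence, the mass distribution principle completes the proof. \qed

\section{The proof of Theorem \ref{thm-rep}}\label{S-5}

The Lyapunov matrix of an ergodic measure on a repeller is defined from the singular values of $(D_xT^n)^{-1}$. The sub-additive variational principle \cite{CFH} says that the pressure defining $\dim_ST$ is the supremum of
\begin{equation}\label{e-vp}
h_\mu(T)+\inf_n\frac1n\int\log\phi^s\big((D_xT^n)^{-1}\big)\,d\mu
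\end{equation}
over invariant, or equivalently ergodic, measures $\mu$ on $K_T$. By Ruelle's inequality, $\dim_ST\leq d$. Identify the repellers by the conjugacies. Since they are expansive, \eqref{e-vp} is upper semi-continuous in $(T,\mu)$, and $\mu$ ranges over a compact set. So $\dim_S$ is upper semi-continuous on $\mathscr V$.

We will prove the following assertion.
\begin{itemize}
\item[($*$)] Let $T\in\mathscr V$ be $C^r$ with $1<r<\infty$, and let $0<s'<\dim_ST$. Arbitrarily $C^r$-close to $T$ there is a map $T'$ such that $\dim_HK_{T''}\geq s'$ for all $T''$ in a $C^1$-neighborhood of $T'$.
\end{itemize}
Let $\mathcal O_k$ be the $C^1$-interior of $\{T'\in\mathscr V:\dim_HK_{T'}>\dim_ST'-1/k\}$. By ($*$) and the semi-continuity of $\dim_S$, the $C^r$ maps in $\mathcal O_k$ are dense in $\mathscr V\cap C^r(\mathbf M,\mathbf M)$ for $1<r<\infty$. (A map with $\dim_ST=0$ lies in $\mathcal O_k$ already.) The cases $r=1,\infty$ follow by smoothing, as in the proof of Theorem \ref{thm-gen}. So ($*$) and Theorem \ref{thm-FS} imply Theorem \ref{thm-rep}.

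To prove ($*$), choose $s\in(s',\dim_ST)$ and an ergodic $\mu$ whose entropy $h$ and Lyapunov matrix $\Lambda$ satisfy $h+\log\phi^s(\Lambda)>0$. Take an admissible $\eps$ so small that $h+\log\phi^s(\Lambda)>(2d+2)\eps$ and that $s,s'$ satisfy the inequality in Proposition \ref{pro-stable}.

\smallskip
{\sl Step 1. An IFS of inverse branches.} Cover $K_T$ by finitely many charts, each the restriction of a chart to a relatively compact set. Assign to each $x\in K_T$, in a Borel way, a chart containing a ball of fixed radius about $x$. Let $A(x)$ be the matrix of $(D_xT)^{-1}$ in these charts. The local inverse branches of $T$ near $K_T$ are uniform contractions with uniformly H\"older differentials. So the proof of Proposition \ref{pro-sub} applies on the natural extension of $(K_T,T,\mu)$, with two changes. We choose $E_0$ so that the assigned chart is constant on it. We also replace the second bound in \eqref{e-block} by
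$$\mu\{y:\operatorname{dist}(T^px,T^py)\leq\delta\text{ for }0\leq p<n\}\leq Ce^{-(h-\eps/2)n},$$
which holds on a set of positive measure for some $\delta>0$ by the Brin--Katok theorem \cite{BrK}.

A point $x$ returning to $E$ at time $N$ now gives an inverse branch $g$ of $T^N$ on $B$. For small $\rho$, the set $g(B)$ contains $x$ and lies in the Bowen ball above with $n=N$. So for large $N$ there are at least $e^{(h-\eps)N}$ distinct branches, and they form a $C^r$ IFS $\G=\{g_w\}_{w\in W}$ on $B$ of type $(\Lambda,\eps,N)$. Distinct branches have disjoint images, because $B$ is connected and $T^N$ is locally injective on these images. We take $N$ so large that $\#W-1>e^{(h-2\eps)N}$.

\smallskip
{\sl Step 2. Separating the attractor from its iterates.} Let $\Pi$ be the coding map of $\G$. Remove one element from $W$ to get $W_0$, and fix $c\in W_0$. The compact set $Y=\bigcup_{0\leq j<N}T^j\Pi(W_0^\N)$ satisfies $TY\subset Y$. The topological entropy of $T^N$ is at most $\log\#W_0$ on $Y$, and equals $\log\#W$ on $\Pi(W^\N)$. Hence there is a word $v$ over $W$ with $z=\Pi(vc^\infty)\notin Y$. The orbit of $z$ enters $Y$, so $z$ is not periodic.

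Let $W_b=\{vc^bu:u\in W_0^{b^2}\}$ and $N_b=(|v|+b+b^2)N$, and let $K_b$ be the attractor of $\{g_w\}_{w\in W_b}$. Then $K_b\to\{z\}$ as $b\to\infty$. We claim that for large $b$,
\begin{equation}\label{e-disj}
K_b\cap T^jK_b=\emptyset\qquad(0<j<N_b).
\end{equation}
Otherwise, along a subsequence there are $x_b\in K_b$ and $0<j_b<N_b$ with $T^{j_b}x_b\in K_b$. The points $x_b$, $T^{j_b}x_b$ and $T^{N_b}x_b$ all tend to $z$. If $j_b$ or $N_b-j_b$ has a bounded subsequence, then $z$ is periodic. If both tend to infinity, the code of $T^{N\lfloor j_b/N\rfloor}x_b$ begins with longer and longer words over $W_0$, and so $z\in Y$. Both conclusions are false, which proves \eqref{e-disj}.

Fix a large $b$, and rename $W_b$, $N_b$, $K_b$ as $W$, $N$, $K_0$. The new IFS $\G$ has type $(\Lambda,\eps,N)$ and $\#W\geq e^{(h-2\eps)N}$. Every $T'$ which is $C^1$-close to $T$ has an IFS $\G_{T'}$ on $B$ formed by the corresponding inverse branches of $T'^N$. It depends continuously on $T'$ in $C^1$. Its attractor lies in $K_{T'}$, because the orbits of its points stay in $V$.

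\smallskip
{\sl Step 3. The perturbation.} By Theorem \ref{thm-ae}(i) and \eqref{e-sub}, there are arbitrarily $C^r$-small maps $\xi_w$ such that the coding map $\Pi'$ of $\{g_w+\xi_w\}$ satisfies $\dim\Pi'_*\nu_W\geq s$. By \eqref{e-disj}, $K_0$ has an open neighborhood $O\subset\bigcup_wg_w(\inte B)$ with $O\cap T^jO=\emptyset$ for $0<j<N$. Fix a smooth function $\chi$, compactly supported in $O$ and equal to $1$ near $K_0$. Define
$$\Psi(x)=x+\chi(x)\,\xi_w(g_w^{-1}x)\qquad(x\in g_w(B)),$$
and $\Psi(x)=x$ elsewhere. If the $\xi_w$ are small, $\Psi$ is a diffeomorphism and $\Psi^{-1}$ is $C^r$-close to the identity. So $T'=\Psi^{-1}\circ T$ is $C^r$-close to $T$.

For $\bw\in W^\N$, the point $x=g_{w_1}(\Pi'\sigma\bw)$ is close to $K_0$, so $\Psi(x)=\Pi'\bw$. For $0<j<N$ we have $T^jx\notin O$, and thus $T'^jx=T^jx$. It follows that
$$T'^N(\Psi^{-1}\Pi'\bw)=\Psi^{-1}\Pi'\sigma\bw.$$
As $\Psi^{-1}\circ\Pi'$ is uniformly close to the coding map of $\G$, it is the coding map of $\G_{T'}$. It sends $\nu_W$ to a measure of dimension at least $s$. Proposition \ref{pro-stable}, applied to $\G_{T'}$, now gives ($*$). \qed

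\section{The proof of Theorem \ref{thm-tr}}\label{S-6}

For an ergodic $\mu$ put $P_\mu(\bt)=h_\mu+\int\log|\det A^\bt|\,d\mu$. This number has the same sign as $\dim_{L,\F^\bt}\mu-d$. The theorem rests on the following local statement.

\begin{pro}\label{pro-tr}
Assume \eqref{e-norm}. For every small $\eps>0$ there is $\delta>0$ such that for every ergodic $\mu$, every $\bt^0\in\Delta$ and a.e.\ $\bt\in\Delta\cap B(\bt^0,\delta)$:
\begin{itemize}
\item[(i)] if $P_\mu(\bt^0)\geq0$, then $\underline{\dim}_H\Pi^\bt_*\mu\geq d-2\eps/\log(1/\theta)$;
\item[(ii)] if $P_\mu(\bt^0)>2\eps$, then $\Pi^\bt_*\mu\ll\Leb_d$.
\end{itemize}
\end{pro}

We begin with a variant of \cite[Lemma 4.7]{FS2} for finite words. The use of \eqref{e-norm} there is attributed to Solomyak.

\begin{lem}\label{lem-tr}
There is $C>0$ such that for all words $a,b$ with $a_1\neq b_1$, all $z,z'\in Z$ and $\rho>0$,
$$\Leb_{\ell d}\{\bt\in\Delta:|f^\bt_a(z)-f^\bt_b(z')|\leq\rho\}\leq C\rho^d.$$
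\end{lem}

\begin{proof}
Let $\theta_i=\max_Z\|Df_i\|$, and suppose that $a_1=1$ and $b_1=2$. For $v\in\R^d$ put $\iota v=((1-\theta_1)v,-(1-\theta_2)v,0,\ldots,0)$. By induction on $|u|$, the derivative of $\bt\mapsto f_u^\bt(z)$ along $\iota v$ has norm at most $|v|$. So the derivative of $G(\bt)=f^\bt_a(z)-f^\bt_b(z')$ along $\iota v$ is within $(\theta_1+\theta_2)|v|$ of $(2-\theta_1-\theta_2)v$. Since $\Delta$ is convex,
$$|G(\bt+\iota v)-G(\bt)|\geq2(1-\theta_1-\theta_2)|v|\qquad(\bt,\ \bt+\iota v\in\Delta).$$
Now apply Fubini's theorem along the planes parallel to $\iota(\R^d)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro-tr}]
Write $P=P_\mu(\bt^0)$ and $\Delta'=\Delta\cap B(\bt^0,\delta)$. For a word $u$, let $\Jac(u)$ be the infimum of $|\det D_zf^\bt_u|$ over $z\in\inte Z$ and $\bt\in\Delta'$. For such $z$ and $\bt$,
$$|f^\bt_{i_{k+1}\ldots i_n}(z)-\Pi^{\bt^0}\sigma^k\bi|\leq\delta/(1-\theta)+\theta^{n-k}\diam Z.$$
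The functions $\log|\det Df_i|$ are bounded and uniformly continuous on $\inte Z$. So if $\delta$ is small in terms of $\eps$, then $\Jac(\bi|n)\geq C^{-1}e^{-\eps n}|\det A_n^{\bt^0}(\bi)|$ for all $\bi$ and $n$. By the theorems of Birkhoff and Shannon--McMillan--Breiman, $\mu$ is a countable sum of measures $\mu'$, each of which satisfies
\begin{equation}\label{e-jac}
\mu'[u]\leq C'e^{-(P-2\eps)|u|}\Jac(u)\qquad\text{for all words }u
\end{equation}
with some constant $C'$. It suffices to treat one such $\mu'$.

Fix a continuous probability density $p$ with compact support in $\inte Z$, and let $p^\bt_u$ be the density of its image under $f_u^\bt$. Let $z,z'$ be independent with density $p$. The integral $\int p_a^\bt p_b^\bt\,dx$ is the value at $0$ of the continuous density of $f^\bt_a(z)-f^\bt_b(z')$. By Lemma \ref{lem-tr} and Fatou's lemma,
$$\int_\Delta\int p^\bt_ap^\bt_b\,dx\,d\bt=O(1)$$
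uniformly over words with $a_1\neq b_1$. The same bound is clear when $a$ and $b$ are both empty. A change of variables gives $\int p^\bt_{wa}p^\bt_{wb}\,dx\leq\Jac(w)^{-1}\int p^\bt_ap^\bt_b\,dx$. Put $F^\bt_n=\sum_{u\in\Sigma_n}\mu'[u]p^\bt_u$. Grouping pairs of words by their common prefix and using \eqref{e-jac}, we get
$$\int_{\Delta'}\|F_n^\bt\|_2^2\,d\bt=O\bigg(\sum_{|w|\leq n}\frac{\mu'[w]^2}{\Jac(w)}\bigg)=O\bigg(\sum_{k=0}^ne^{-(P-2\eps)k}\bigg).$$
This is $O(e^{2\eps n})$ in case (i) and $O(1)$ in case (ii).

Let $\nu^\bt=\Pi^\bt_*\mu'$ and $\rho_n=\theta^n\diam Z$. For $u\in\Sigma_n$, the set $f_u^\bt(Z)$ has diameter at most $\rho_n$ and contains both $\Pi^\bt[u]$ and the support of $p_u^\bt$. Hence
$$(\nu^\bt\times\nu^\bt)\{|x-y|\leq\rho_n\}\leq\iint_{|x-y|\leq3\rho_n}F^\bt_n(x)F^\bt_n(y)\,dx\,dy=O\big(\rho_n^d\|F_n^\bt\|_2^2\big).$$
Both assertions now follow from Lemma \ref{lem-energy}.
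\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tr}]
Any subset of $\Delta$ is covered by countably many balls of radius $\delta$ centered in that subset. For (i), cover $\{P_\mu\geq0\}$ and $\{P_\mu>2\eps\}$ in this way, apply Proposition \ref{pro-tr}, and let $\eps\to0$ along a sequence. For (ii), do the same with the sets of $\bt$ at which some ergodic measure $\mu$ has $P_\mu(\bt)\geq0$, respectively $P_\mu(\bt)>2\eps$, choosing such a measure at each center. By Theorem \ref{thm-FS}, the first set is $\{\dim_S\F^\bt\geq d\}$, and the second increases to $\{\dim_S\F^\bt>d\}$ as $\eps\to0$.
\end{proof}

\section{The proof of Theorem \ref{thm-ex} and final questions}\label{S-7}

The example is a skew product in which the series expressing the effect of a translation telescopes.

\begin{proof}[Proof of Theorem \ref{thm-ex}]
Assume $\eps<1$. We first choose $\ell\geq2$, $0<\lambda<\eps/3$ and $0<\beta<\min\{\lambda,1/(\ell+1)\}$ such that $\Lambda=\diag(\lambda,\ldots,\lambda,\beta)$ satisfies
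\begin{equation}\label{e-par}
\ell\,\phi^s(\Lambda)=1,\qquad\frac{\log\ell}{\log(1/\beta)}<\max\{0,s-d+1\}+\frac\eps2.
\end{equation}
If $s\leq d-1$, take $\ell$ large, $\lambda=\ell^{-1/s}$, and then $\beta$ small. If $s>d-1$, fix $\lambda$, put $\beta=(\ell\lambda^{d-1})^{-1/(s-d+1)}$, and take $\ell$ large. Next choose $m\in\N$ with
\begin{equation}\label{e-m}
\frac{\ell\log(m+1)}{m\log(1/\lambda)}<\frac\eps2.
\end{equation}

For $\bi\in\Sigma$ let $\tau(\bi)=\inf\{k\geq1:i_{k+1}=i_1\}$, and define
$$u(\bi)=\begin{cases}1-\lambda^{\tau(\bi)}&\text{if }\tau(\bi)\leq m,\\1&\text{otherwise.}\end{cases}$$
This function depends only on $\bi|(m+1)$. The maps $S_i(y)=\beta y+i/(\ell+1)$ send $[0,1]$ to disjoint closed subintervals of $(0,1)$. So there is a smooth function $U:\R\to[1/2,1]$ which, for every $\bi$, equals $u(\bi)$ on a neighborhood of $S_{\bi|(m+1)}[0,1]$. For $(y,x)\in\R\times\R^{d-1}$ put
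$$f_i(y,x)=\Big(S_i(y),\ \lambda\frac{U(y)}{U(S_i(y))}\,x\Big),\qquad Z=[0,1]\times\{x:|x|\leq\delta\}.$$
These diffeomorphisms map $Z$ onto disjoint subsets of $\inte Z$. Their differentials are lower triangular, with norm at most $2\lambda+O(\delta)$ on $Z$. We fix $\delta$ so that this is less than $\eps$.

Write $\Pi^\bt\bi=(y^\bt(\bi),x^\bt(\bi))$, and let $\xi_k\in\R^{d-1}$ be the $x$-component of $\bt_k$. We have $y^\bt(\bi)=y^0(\bi)+O(|\bt|)$ uniformly in $\bi$. So for all small $\bt$, the function $U$ equals $u(\sigma\bi)$ near $y^\bt(\sigma\bi)$, and equals $u(\bi)$ near $S_{i_1}(y^\bt(\sigma\bi))$. Therefore
$$A^\bt_n(\bi)=\diag\Big(\beta^n,\ \lambda^n\frac{u(\sigma^n\bi)}{u(\bi)}I_{d-1}\Big).$$
Since $1/2\leq u\leq1$, \eqref{e-par} gives $\dim_S\F^\bt=s$.

For the same reason, $u(\bi)x^\bt(\bi)=\lambda u(\sigma\bi)x^\bt(\sigma\bi)+u(\bi)\xi_{i_1}$. Iterating, we get
$$u(\bi)x^\bt(\bi)=\sum_{k=1}^\ell\xi_k\sum_{n\geq0:\ i_{n+1}=k}\lambda^nu(\sigma^n\bi).$$
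Fix $k$, and let $n$ be an index of the inner sum. If there is a next index $n'$ and $n'-n\leq m$, the term with index $n$ is $\lambda^n-\lambda^{n'}$. Otherwise it is $\lambda^n$. So the inner sum equals $\sum_{n\in N_k(\bi)}\lambda^n$, where $N_k(\bi)$ consists of those indices which are not preceded by another index within distance $m$.

The set $N_k(\bi)$ meets any $m$ consecutive integers at most once. Hence the tuple $(N_k(\bi)\cap[0,mn))_{k=1}^\ell$ takes at most $(m+1)^{\ell n}$ values, and it determines $u(\bi)x^\bt(\bi)$ up to $O(\lambda^{mn})$. As $u$ takes finitely many values, \eqref{e-m} shows that $\overline{\dim}_B\,x^\bt(\Sigma)<\eps/2$. Also $\overline{\dim}_B\,y^\bt(\Sigma)\leq\log\ell/\log(1/\beta)$. Since $K^\bt\subset y^\bt(\Sigma)\times x^\bt(\Sigma)$, the theorem follows from \eqref{e-par}.
\end{proof}

We end with two problems which our arguments leave open.

\medskip
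\noindent{\bf Question A.} Does Theorem \ref{thm-ae} hold for $r=1$? H\"older continuity is used in Step 3 of the proof of Proposition \ref{pro-key} and in Proposition \ref{pro-sub}. Theorems \ref{thm-gen}--\ref{thm-tr} do cover $r=1$.

\medskip
\noindent{\bf Question B.} Does the dimension formula hold for almost every translation of a real analytic IFS on a convex set satisfying \eqref{e-norm}? The function $U$ in our example is not analytic.

\begin{thebibliography}{99}

\bibitem{BHR} B. B\'ar\'any, M. Hochman and A. Rapaport, Hausdorff dimension of planar self-affine sets and measures. {\it Invent. Math.} 216 (2019).

\bibitem{BK} B. B\'ar\'any and A. K\"aenm\"aki, Dimension of planar non-conformal attractors with triangular derivative matrices. arXiv:2308.09590.

\bibitem{Bowen} R. Bowen, Hausdorff dimension of quasi-circles. {\it Publ. Math. IH\'ES} 50 (1979).

\bibitem{BrK} M. Brin and A. Katok, On local entropy. In {\it Geometric Dynamics}, Lecture Notes in Math. 1007, Springer, 1983.

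\bibitem{CFH} Y.-L. Cao, D.-J. Feng and W. Huang, The thermodynamic formalism for sub-additive potentials. {\it Discrete Contin. Dyn. Syst.} 20 (2008).

\bibitem{CPZ} Y. Cao, Y. Pesin and Y. Zhao, Dimension estimates for non-conformal repellers and continuity of sub-additive topological pressure. {\it Geom. Funct. Anal.} 29 (2019).

\bibitem{Falconer88} K. J. Falconer, The Hausdorff dimension of self-affine fractals. {\it Math. Proc. Cambridge Philos. Soc.} 103 (1988).

\bibitem{Falconer94} K. J. Falconer, Bounded distortion and dimension for non-conformal repellers. {\it Math. Proc. Cambridge Philos. Soc.} 115 (1994).

\bibitem{Feng} D.-J. Feng, Dimension of invariant measures for affine iterated function systems. {\it Duke Math. J.} 172 (2023).

\bibitem{FSh} D.-J. Feng and P. Shmerkin, Non-conformal repellers and the continuity of pressure for matrix cocycles. {\it Geom. Funct. Anal.} 24 (2014).

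\bibitem{FS1} D.-J. Feng and K. Simon, Dimension estimates for $C^1$ iterated function systems and repellers. Part I. {\it Ergodic Theory Dynam. Systems} 43 (2023); arXiv:2007.15320.

\bibitem{FS2} D.-J. Feng and K. Simon, Dimension estimates for $C^1$ iterated function systems and repellers. Part II. {\it Ergodic Theory Dynam. Systems} 42 (2022); arXiv:2106.14393.

\bibitem{HS} M. Hochman and P. Shmerkin, Local entropy averages and projections of fractal measures. {\it Ann. of Math.} 175 (2012).

\bibitem{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces. {\it Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{JPS} T. Jordan, M. Pollicott and K. Simon, Hausdorff dimension for randomly perturbed self affine attractors. {\it Comm. Math. Phys.} 270 (2007).

\bibitem{KaHu} V. Kaloshin and B. R. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I. {\it Ann. of Math.} 165 (2007).

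\bibitem{Katok} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. {\it Publ. Math. IH\'ES} 51 (1980).

\bibitem{KH} A. Katok and B. Hasselblatt, {\it Introduction to the Modern Theory of Dynamical Systems}, with a supplement by A. Katok and L. Mendoza. Cambridge University Press, 1995.

\bibitem{LY} F. Ledrappier and L.-S. Young, Dimension formula for random transformations. {\it Comm. Math. Phys.} 117 (1988).

\bibitem{LPTX} J. Li, W. Pan, Y. Tong and D. Xu, Dimensions of surface repellers and attractors of non-linear planar IFSs. arXiv:2608.30744.

\bibitem{LPZ} J. Li, W. Pan and Z. Zhang, Dimension of affine iterated function systems on $\R^d$. arXiv:2610.15485.

\bibitem{Mattila} P. Mattila, {\it Geometry of Sets and Measures in Euclidean Spaces}. Cambridge University Press, 1995.

\bibitem{PS} Y. Peres and B. Solomyak, Absolute continuity of Bernoulli convolutions, a simple proof. {\it Math. Res. Lett.} 3 (1996).

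\bibitem{PU} F. Przytycki and M. Urba\'nski, {\it Conformal Fractals: Ergodic Theory Methods}. Cambridge University Press, 2010.

\bibitem{Ruelle} D. Ruelle, Repellers for real analytic maps. {\it Ergodic Theory Dynam. Systems} 2 (1982).

\bibitem{Solomyak} B. Solomyak, Measure and dimension for some fractal families. {\it Math. Proc. Cambridge Philos. Soc.} 124 (1998).

\bibitem{Zhang} Y. Zhang, Dynamical upper bounds for Hausdorff dimension of invariant sets. {\it Ergodic Theory Dynam. Systems} 17 (1997).

\end{thebibliography}

\end{document}
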